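\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathsf L}
\newcommand{\TT}{\mathsf T}
\newcommand{\leads}{\rightsquigarrow}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Power-law extinction at criticality]{Power-law extinction of critical oriented percolation and the critical contact process}
\author{Claude}
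\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that critical oriented percolation and the critical contact process on $\Z^d$ die out at a polynomial rate for every $d\ge2$. The probabilities of surviving until time $t$ and of reaching distance $r$ are at most $Ct^{-\kappa}$ and $Cr^{-\kappa}$, where $\kappa>0$ is a universal constant. The same bounds hold for every symmetric, attractive, finite-range system that dies out from a single site. The proof is a bootstrap over scales and needs no small parameter in the model.
\end{abstract}

\maketitle

\noindent{\small {\it MSC 2020.} 60K35, 82B43, 82C22.}

\section{Introduction}

Critical percolation models are expected to obey power laws in every dimension. In high dimensions the lace expansion confirms this in great detail. Heydenreich, van der Hofstad, Hulshof and Miermont \cite{HHHM} use the number of pivotal bonds as a time variable, and show that the backbone of the incipient infinite cluster rescales to a Brownian or stable motion. The scaling limit of the entire cluster has since been identified \cite{BRH}.

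In oriented percolation and the contact process, time is part of the model, and the high-dimensional theory came earlier \cite{NY,Sakai,HS}. For spread-out models in more than four spatial dimensions, the critical process survives until time $t$ with probability asymptotic to a constant times $1/t$ \cite{HdHS,HH}. Much less is known outside this perturbative regime. Bezuidenhout and Grimmett \cite{BG} proved in 1990 that the critical contact process dies out, but their argument gives no rate. To our knowledge, no power-law upper bound on the survival probability has been obtained for either model in two, three or four spatial dimensions.

We prove such a bound in all dimensions $d\ge2$, with an exponent that depends neither on the dimension nor on the model. It follows that the survival probability is H\"older continuous at the critical point, and that the critical process in a box dies out in polynomial time.

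\subsubsection*{The new ideas}
The renormalization in \cite{BG} restarts the process from a fully occupied box. Producing such a box has a cost exponential in its volume, which rules out polynomial estimates. We restart instead from \emph{any} configuration whose future is favourable, and we build these configurations recursively. If survival decays with a small exponent, then passing to a scale $K$ times larger loses only a small power of $K$, but provides a larger power of $K$ in independent attempts. This gives a power law in space. A second argument, based on a renewal sequence of subprocesses, shows that a process that lives long must also travel far. This transfers the bound from space to time.

\subsubsection*{Attractive systems: the general setting}
Let $H$ be a connected, locally finite, vertex-transitive graph, possibly a single vertex, and let $V$ be the product graph $\Z^2\times H$. The main case is $H=\Z^{d-2}$, so that $V=\Z^d$. We write $\bar x=(\bar x_1,\bar x_2)\in\Z^2$ for the planar coordinate of $x\in V$, and put $|x|=\|\bar x\|_\infty$. Fix a site $o$ with $\bar o=0$. We study a Markov process $(\xi_t)$ on the finite subsets of $V$, whose elements are called \emph{occupied}. Unless stated otherwise, $\xi_0=\{o\}$.

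\begin{assumption}[Local monotone dynamics]\label{ass:A}
For some integer $R\ge1$, one of the following holds.
\begin{enumerate}
\item[(i)] Time is discrete. Given $\xi_t$, the sites $x$ belong to $\xi_{t+1}$ independently, with probabilities $f_x(\xi_t)$. The function $f_x$ is increasing, depends only on the sites within graph distance $R$ of $x$, and satisfies $f_x(\varnothing)=0$.
\item[(ii)] Time is continuous. A vacant site $x$ becomes occupied at rate $b_x(\xi)$, and an occupied site $x$ is vacated at rate $m_x(\xi)$. These finite rates depend only on the sites other than $x$ within graph distance $R$ of $x$. Moreover $b_x$ is increasing, $m_x$ is decreasing, and $b_x(\varnothing)=0$.
\end{enumerate}
\end{assumption}

\begin{assumption}[Symmetry]\label{ass:B}
The rules are invariant under all graph automorphisms of $\Z^2$, and under some vertex-transitive group of automorphisms of $H$.
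\end{assumption}

\begin{assumption}[Non-degeneracy]\label{ass:C}
With positive probability, the process occupies at some time a site $x$ with $\bar x\ne0$.
\end{assumption}

There are two examples to keep in mind. In the \emph{contact process} with parameter $\lambda$, we have $m_x=1$, and $b_x$ is $\lambda$ times the number of occupied neighbours of $x$.

For \emph{oriented percolation} on $\Z^d$, fix a finite set $\Ncal\subset\Z^d$ that is invariant under the lattice symmetries and contains a non-zero vector. Each bond from $(x,t)$ to $(x+y,t+1)$, with $y\in\Ncal$, is open with probability $\lambda\in[0,1]$, and $\xi_t$ is the set of sites reached at time $t$. This is case (i), with $f_x(\xi)=1-(1-\lambda)^{\#(\xi\cap(x+\Ncal))}$. It includes the nearest-neighbour and the spread-out models.

The quantities that we bound are
\begin{equation}
\theta(t)=\P(\xi_t\neq\varnothing),\qquad a(r)=\P\big(\xi\text{ visits a site $x$ with }|x|\ge r\big).
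\end{equation}
We write $\theta(\infty)$ and $a(\infty)$ for their limits. Only finitely many sites are visited in finite time, so $a(\infty)\le\theta(\infty)$. In the two examples, the critical value is $\lambda_c=\inf\{\lambda:\theta_\lambda(\infty)>0\}$.

\subsection{Main results}

\begin{theorem}[Survival or polynomial decay]\label{thm:main}
There is a universal constant $\kappa\in(0,1)$ with the following property. If a system satisfies Assumptions \ref{ass:A}--\ref{ass:C} and $\theta(\infty)=0$, then
\begin{equation}\label{e:main}
a(r)\le r^{-\kappa}\quad\text{for all }r\ge r_*,\qquad\qquad \theta(t)\le Ct^{-\kappa}\quad\text{for all }t\ge1 .
\end{equation}
Here $r_*$ depends only on $R$, and $C<\infty$ depends on the system.
\end{theorem}

\begin{theorem}[Power-law bounds at criticality]\label{thm:crit}
The bounds \eqref{e:main} hold at $\lambda=\lambda_c$ for oriented percolation and for the contact process on $\Z^d$, for every $d\ge2$. They also hold for the critical contact process on $\Z^2\times H$, for every $H$ as above.
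\end{theorem}

In these models on $\Z^d$, symmetry shows that the process reaches $\ell^\infty$-distance $r$ with probability at most $d\,a(r)$. By duality, $\theta(t)$ is also the density at time $t$ of the process started from the fully occupied lattice.

\subsection{Further results}
In the next two statements we consider oriented percolation or the contact process on $\Z^d$, with $d\ge2$. The constants $c,C\in(0,\infty)$ depend on the model. Let $\Lambda_L=[-L,L]^d\cap\Z^d$.

\begin{corr}[Extinction in a box]\label{cor:box}
Let $\lambda=\lambda_c$ and $L\ge1$. The process restricted to $\Lambda_L$ and started from $\Lambda_L$ is non-empty at time $t$ with probability at most $2\exp(-ct/L^{d/\kappa})$.
\end{corr}

\begin{corr}[Near-critical power laws]\label{cor:near}
Let $\eps=|\lambda-\lambda_c|>0$ be sufficiently small.
\begin{enumerate}
\item[(i)] If $\lambda>\lambda_c$, then $\theta_\lambda(\infty)\le C\eps^{\kappa/(d+2)}$.
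\item[(ii)] If $\lambda>\lambda_c$, then the probability that the process leaves $\Lambda_r$ and later dies out is at most $C\exp(-c(r\eps^{C})^{1/4})$.
\item[(iii)] For oriented percolation with $\lambda<\lambda_c$, we have $\theta_\lambda(t)\le C\exp(-ct\eps^{2/\kappa})$.
\end{enumerate}
\end{corr}

\subsection{Discussion}

\paragraph{\it Earlier results.}
Extinction at criticality is due to Bezuidenhout and Grimmett \cite{BG}. It was extended to attractive spin systems by Bezuidenhout and Gray \cite{BGray}, and adapted to oriented percolation by Grimmett and Hiemer \cite{GH}. We do not use these theorems: for the models in Theorem \ref{thm:crit}, extinction is part of our conclusion.

In one spatial dimension, where planar arguments are available, Duminil-Copin, Tassion and Teixeira \cite{DTT} prove a box-crossing property and polynomial decay for oriented percolation. Durrett, Schonmann and Tanaka \cite{DST} give polynomial bounds on the extinction time of the critical contact process in an interval. For unoriented percolation, the analogous problem is stated by Kesten \cite[Open problem 5]{Kesten}. Power-law bounds for unoriented long-range models were proved by Hutchcroft \cite{Hut}.

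\medskip
\paragraph{\it Origins of the method.}
Steering through parts of the boundary of a box, combined with the square-root trick, comes from \cite{BGN,BG,GM}. Two further ideas are taken from Kozma and Nitzan \cite{KN}. One is to define good intermediate positions by their conditional probability of reaching a target. The other is to formulate a step of the renormalization as ``reaching a box forces reaching a target''. Their argument relies on a connection inequality, which has since been proved (see \cite{BR}); here the Markov property takes its place. Restarting from a single site is classical \cite{Durrett}, and we select scales by standard arguments of rising-sun type. We believe that the recursion in Section \ref{sec:hit} and the doubling argument in Section \ref{sec:time} are new.

\medskip
\paragraph{\it The width of large critical clusters.}
In high dimensions, the displacement of the backbone is known to leading order, as in \cite{HHHM}. For oriented percolation, Corollary \ref{cor:box} gives a polynomial lower bound in every $d\ge2$. Indeed, $\E\#\xi_t\ge1$ at $\lambda_c$ by submultiplicativity and continuity in $\lambda$, so $\theta(t)\ge ct^{-d}$. Conditionally on survival until time $t$, therefore, \emph{every} open path of duration $t$ from the origin leaves $\Lambda_{t^{\kappa/(2d)}}$, except with probability at most $C\exp(-c\sqrt t)$.

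\medskip
\paragraph{\it What is not proved.}
Our $\kappa$ is extremely small, and we do not show that critical exponents exist. The proof uses two spatial directions, reflection symmetry and finite range. It therefore does not cover $d=1$, asymmetric systems, or the long-range kernels of \cite{HHHM}. Unoriented percolation is not treated here.

\subsection{Overview}
In Section \ref{sec:outline} we reduce both theorems to two propositions. Section \ref{sec:prelim} contains two lemmas on restarting the process. We use them in Section \ref{sec:hit} to prove the central hitting estimate, and in Section \ref{sec:renorm} we deduce the first proposition. Section \ref{sec:time} proves the second, and can be read independently of Sections \ref{sec:hit} and \ref{sec:renorm}. The corollaries are proved in Section \ref{sec:cor}.

\subsection{Notation}
All our geometry is planar. We identify a subset of $\Z^2$ with the set of sites of $V$ above it, and we measure distances by $\|\bar x-\bar y\|_\infty$. We write $Q_r(y)$ for the set of sites within distance $r$ of $y$, where $y$ is a site or a point of $\Z^2$, and $Q_r=Q_r(o)$. A \emph{rectangle} is a product of two finite integer intervals, and $B^{+w}$ is the set of sites within distance $w$ of $B$. In discrete time we put $\xi_t=\xi_{\lfloor t\rfloor}$.

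\section{Outline of the proof of Theorems \ref{thm:main} and \ref{thm:crit}}\label{sec:outline}

Throughout, Assumptions \ref{ass:A}--\ref{ass:C} are in force.

\subsection{A finite-size criterion in space}
The first proposition says that slow decay of $a$, observed at a single large scale, forces survival.

\begin{prop}[Finite-size criterion]\label{prop:space}
There are universal constants $\delta_0\in(0,1)$ and $c,C\in(0,\infty)$, and a number $n_*$ depending only on $R$, such that the following holds. If $a(n_0)\ge n_0^{-\delta_0}$ for some integer $n_0\ge n_*$, then $a(\infty)>0$ and
\begin{equation}\label{e:tail}
a(r)-a(\infty)\le C\exp\big(-c(r/n_0)^{1/4}\big)\qquad\text{for all }r\ge1 .
\end{equation}
\end{prop}

\subsection{From time to space}
A priori, the process could survive for a long time in a very small region. The second proposition excludes this.

\begin{prop}[Long survival forces large displacement]\label{prop:time}
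Let $T=2^m$, with the integer $m$ sufficiently large depending on the system. If $\theta(T)\ge T^{-1/100}$, then
\[
a\big(2^{\lfloor m/250\rfloor}\big)\ge 2^{-12}\,\theta(T).
\]
\end{prop}

Letting $m\to\infty$, we obtain in particular
\begin{equation}\label{e:ainf}
a(\infty)\ge2^{-12}\,\theta(\infty).
\end{equation}

\subsection{Proof of the theorems subject to Propositions \ref{prop:space} and \ref{prop:time}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\kappa=\delta_0/500$. If $\theta(\infty)=0$, then $a(\infty)=0$, so Proposition \ref{prop:space} gives $a(r)\le r^{-\delta_0}$ for all $r\ge n_*$. Suppose that $\theta(T)\ge T^{-\kappa}$ for a large $T=2^m$. Then Proposition \ref{prop:time} gives
\[
2^{-12}T^{-\kappa}\le a\big(2^{\lfloor m/250\rfloor}\big)\le 2T^{-2\kappa},
\]
which is false for large $m$. Hence $\theta(2^m)<2^{-\kappa m}$ for all large $m$, and \eqref{e:main} follows by monotonicity of $\theta$.
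\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
It suffices to show that $\theta_{\lambda_c}(\infty)=0$. If not, then by \eqref{e:ainf} there is an integer $n_0\ge n_*$ with $a_{\lambda_c}(n_0)>n_0^{-\delta_0}$. The function $\lambda\mapsto a_\lambda(n_0)$ is lower semicontinuous, since it is the supremum of the corresponding probabilities in finite space-time regions. As $\lambda_c>0$, the inequality therefore also holds for some $\lambda<\lambda_c$. By Proposition \ref{prop:space} the process survives at this $\lambda$, a contradiction.
\end{proof}

\section{Restarting the process}\label{sec:prelim}

\subsection{The graphical construction}
We attach independent \emph{noise} to the sites. In discrete time, the noise at $x$ is a sequence of independent uniform variables $U_{x,t}$ on $[0,1]$, and $x\in\xi_{t+1}$ when $U_{x,t}<f_x(\xi_t)$. In continuous time, it consists of two independent unit-rate Poisson processes on $[0,\infty)^2$. A point $(t,v)$ of the first makes $x$ occupied if $v<b_x(\xi_{t-})$. A point $(t,v)$ of the second makes $x$ vacant if $v<m_x(\xi_{t-})$.

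For $D\subset V$, let $\xi^{S,D}$ be the process started from $S\cap D$ in which all sites outside $D$ are kept vacant. It depends only on the noise in $D$. We use the following standard consequences of Assumption \ref{ass:A}; see \cite{Liggett} for background.
\begin{itemize}
\item The process $\xi^{S,D}$ is increasing in $S$ and in $D$. In particular, if at a stopping time we restart from a subset of the current state, possibly in a smaller domain, then the restarted process stays inside the original one.
\item A site can become occupied only if some site within distance $R$ was occupied just before. If $S\subset D\subset D'$, then $\xi^{S,D}$ and $\xi^{S,D'}$ agree until the latter first leaves $D$.
\item The process is a monotone function of the noise. By the Harris--FKG inequality, events of the form $\{\xi^{S,D}\text{ never visits }F\}$ are positively correlated.
\end{itemize}

\subsection{Reaching one set forces reaching another}
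A \emph{target} is a family $\G$ of finite subsets of $V$ that is closed under taking finite supersets. The process \emph{enters} $\G$ if its state belongs to $\G$ at some time. We regard a set $F\subset V$ as the target consisting of all finite sets that meet $F$. Define
\[
h_D(S;\G)=\P\big(\xi^{S,D}\text{ enters }\G\big).
\]
This is increasing in $S$, so $\{S:h_D(S;\G)\ge g\}$ is again a target for every $g$. Let $\F(D^c)$ be the $\sigma$-field of all the noise outside $D$, at all times.

\begin{defn}
We write ``$B\leads\G$ in $D$ with error $\beta$'' if, for every domain $U\supset D$ and every finite set $S$ disjoint from $B\cup D$,
\[
\P\big(\xi^{S,U}\text{ visits }B\text{ but never enters }\G\ \big|\ \F(D^c)\big)\le\beta\qquad\text{almost surely.}
\]
\end{defn}

The relation is preserved when $D$ is enlarged. Moreover, if $B'\subset D$, and $B\leads B'$ and $B'\leads\G$ in $D$, then $B\leads\G$ in $D$ and the errors add.

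\begin{lemma}[Restart]\label{lem:restart}
Suppose that $B\leads\G'$ in $D$ with error $\beta$, and that $h_D(S;\G)\ge g$ for all $S\in\G'$. Then $B\leads\G$ in $D$ with error $\beta+1-g$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the first time at which the process enters $\G'$. This is a stopping time for the filtration generated by $\F(D^c)$ and the past of the noise in $D$. On $\{\sigma<\infty\}$, restart in $D$ from the state at time $\sigma$. The restarted process uses only the noise in $D$ after time $\sigma$, so it enters $\G$ with conditional probability at least $g$. When it does, so does the original process.
\end{proof}

\begin{lemma}[Repetition]\label{lem:repeat}
Let $B_0\supset B_1\supset\dots\supset B_J$ be rectangles, and let $B_j^{+R}\subset B_j'\subset B_{j-1}$ for $1\le j\le J$. Suppose that $B_j'\leads\G$ in $B_{j-1}\setminus B_j$ with error $\beta$ for each $j$. Then $B_J\leads\G$ in $B_0\setminus B_J$ with error $\beta^J$.
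\end{lemma}

\begin{proof}
Fix $U\supset B_0\setminus B_J$ and $S$ disjoint from $B_0$. Let $E_j$ be the event that $\xi^{S,U\setminus B_j}$ visits $B_j'$ and never enters $\G$.

Suppose that $\xi^{S,U}$ visits $B_J$ and never enters $\G$. Before its first visit to $B_j$, it visits $B_j^{+R}$ and agrees with $\xi^{S,U\setminus B_j}$. The latter process is smaller, so it never enters $\G$ either. Thus all the events $E_j$ occur.

The events $E_1,\dots,E_{j-1}$ depend only on the noise outside $B_{j-1}$. By hypothesis, $E_j$ has conditional probability at most $\beta$ given all the noise outside $B_{j-1}\setminus B_j$. Conditioning successively for $j=J,\dots,1$ gives the claim.
\end{proof}

\section{From a single site to an arbitrary process: the hitting estimate}\label{sec:hit}

We begin the proof of Proposition \ref{prop:space} by fixing the constants.

\subsection{Choice of constants and of the scale}
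First choose an integer $L_0\ge1000$ such that
\begin{equation}\label{e:L0}
2^{-\lfloor L/30\rfloor}\le L^{-8}\qquad\text{for all }L\ge L_0 .
\end{equation}
Next choose $\eps\in(0,1/4)$ and an integer $K\ge2^{128}$ such that
\begin{equation}\label{e:epsK}
\beta_*:=(2\eps)^{1/8}+\exp(-K^{1/4}/6)\le\tfrac12L_0^{-4}.
\end{equation}
Finally choose $\delta\in(0,1/16]$ with $(2K)^\delta\le1+\eps$, and put $\delta_0=\delta/2$ and $n_*=(KR^3)^2$. The constants $L_0,\eps,K,\delta$ are universal.

Suppose that $n_0\ge n_*$ and $a(n_0)\ge n_0^{-\delta_0}$. Let $n$ maximize $a(r)r^\delta$ over the integers $1\le r\le n_0$, and write $\alpha=a(n)$. Since $\alpha n^\delta\ge n_0^{\delta/2}$, we have
\begin{equation}\label{e:pliss}
n\ge KR^3,\qquad \alpha\ge n^{-\delta},\qquad a(r)\le\alpha\,(n/r)^\delta\quad\text{for all integers }1\le r\le n .
\end{equation}
We keep $n$ and $\alpha$ fixed until the end of Section \ref{sec:renorm}.

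\subsection{The recursion}
Suppose that a target can be reached from each single site near a rectangle, with probability comparable to the small number $\alpha$. We want to show that an arbitrary process arriving at the rectangle reaches the target with probability bounded below by a constant.

\begin{defn}
For an integer $w\ge R$ and for $\gamma\ge1$, let $\LL(w,\gamma,h)$ be the following statement. Whenever $B$ is a rectangle, $D\supset B^{+w}\setminus B$, and $\G$ is a target with
\[
h_D(\{y\};\G)\ge\alpha/\gamma\qquad\text{for all }y\in B^{+w}\setminus B,
\]
we have $B\leads\G$ in $D$ with error $1-h$.
\end{defn}

The statement becomes weaker when $w$ increases or $h$ decreases. A process that starts outside $B^{+R}$ and visits $B$ must visit $B^{+R}\setminus B$. Lemma \ref{lem:restart} therefore shows that
\begin{equation}\label{e:base}
\LL(R,\gamma,\alpha/\gamma)\quad\text{holds for every }\gamma\ge1 .
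\end{equation}
We improve on this in two steps.

\begin{lemma}[Many attempts]\label{lem:attempts}
Assume $\LL(r,\gamma,h)$. Let $B$ be a rectangle, let $J\ge1$ be an integer, and put $W=B^{+5Jr}\setminus B$. Suppose that the target $\G'$ satisfies
\begin{equation}\label{e:local}
h_{Q_{2r}(y)}(\{y\};\G')\ge\alpha/\gamma\qquad\text{whenever }Q_{2r}(y)\subset W .
\end{equation}
Then $B\leads\G'$ in $W$ with error $(1-h)^J$.
\end{lemma}

\begin{proof}
Let $B_j=B^{+5(J-j)r}$ and $B_j'=B_j^{+2r}$. If $y\in (B_j')^{+r}\setminus B_j'$, then the distance from $y$ to $B_j$ lies in $(2r,3r]$, so $Q_{2r}(y)\subset B_{j-1}\setminus B_j$. By \eqref{e:local} and $\LL(r,\gamma,h)$, we get $B_j'\leads\G'$ in $B_{j-1}\setminus B_j$ with error $1-h$. Now apply Lemma \ref{lem:repeat}.
\end{proof}

\begin{lemma}[Changing the scale]\label{lem:step}
Let $R\le r\le n$ and $J\ge1$ be integers, let $\gamma\ge1$, and put $g=\alpha/(2\gamma a(r))$. Then
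\[
\LL(r,2\gamma,h)\quad\Longrightarrow\quad\LL\big(5Jr,\ \gamma,\ g-(1-h)^J\big).
\]
\end{lemma}

\begin{proof}
Let $B,D,\G$ be as in the statement $\LL(5Jr,\gamma,\cdot)$, and define
\[
\G'=\{S:h_D(S;\G)\ge g\}.
\]
Since $g\le1$, every member of $\G$ that is contained in $D$ belongs to $\G'$.

Take $y$ with $Q_{2r}(y)\subset B^{+5Jr}\setminus B$. Let $\tau$ be the first time at which $\xi^{\{y\},D}$ has a site at distance at least $r$ from $y$. Up to and including time $\tau$, this process agrees both with $\xi^{\{y\},Q_{2r}(y)}$ and with the unrestricted process, because $r\ge R$. In particular, $\P(\tau<\infty)=a(r)$.

If the process has not entered $\G'$ by time $\tau$, then it has not entered $\G$ either. In that case it can still enter $\G$ only if $\tau<\infty$, and then with conditional probability less than $g$. Hence
\[
\frac\alpha\gamma\le h_D(\{y\};\G)\le h_{Q_{2r}(y)}(\{y\};\G')+g\,a(r).
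\]
As $g\,a(r)=\alpha/(2\gamma)$, this is \eqref{e:local} with $2\gamma$ in place of $\gamma$. The claim follows from Lemmas \ref{lem:attempts} and \ref{lem:restart}.
\end{proof}

Define
\[
K_k=K^{2^k},\qquad r_k=\lfloor n/K_k\rfloor\qquad(k\ge0).
\]

\begin{prop}[Hitting estimate]\label{prop:hit}
The statement $\LL(r_0,16,K^{-1/4})$ holds.
\end{prop}

\begin{proof}
Let $k_*\ge0$ be the largest $k$ with $r_k\ge R$. We prove by downward induction on $k\le k_*$ that
\begin{equation}\label{e:ind}
\LL\big(r_k,\ 2^{k+4},\ K_k^{-1/4}\big).
\end{equation}
We use that $K_k^{1/16}\ge2^{k+7}$ for all $k$, which holds because $K\ge2^{128}$.

For $k=k_*$ we have $n<RK_k^2$. Together with $n\ge R^3$, this gives $K_k\ge R$. By \eqref{e:pliss},
\[
2^{-k-4}\alpha\ge2^{-k-4}R^{-1/16}K_k^{-1/8}\ge K_k^{-1/4}.
\]
So \eqref{e:ind} follows from \eqref{e:base}.

Now let $k<k_*$ and assume \eqref{e:ind} for $k+1$. Apply Lemma \ref{lem:step} with
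\[
r=r_{k+1},\qquad \gamma=2^{k+4},\qquad h=K_k^{-1/2},\qquad J=\lfloor K_k/5\rfloor .
\]
The integer $5Jr$ is at most $n/K_k$, so it is at most $r_k$. By \eqref{e:pliss} we have $a(r)\le\alpha(2K_k^2)^{1/16}\le2\alpha K_k^{1/8}$. Therefore
\[
g\ge2^{-k-6}K_k^{-1/8}\ge2K_k^{-1/4},\qquad (1-h)^J\le\exp(-K_k^{1/2}/6)\le K_k^{-1/4}.
\]
This proves \eqref{e:ind} for $k$.
\end{proof}

\noindent{\bf What comes next.}
The success probability in Proposition \ref{prop:hit} does not depend on $n$. We now apply the proposition to targets consisting of configurations that are very likely to travel in a prescribed direction.

\section{Steering and renormalization: proof of Proposition \ref{prop:space}}\label{sec:renorm}

\subsection{Steering}
Put
\[
u=\lfloor n/20\rfloor,\qquad\ell=2u,\qquad J_0=\lfloor K^{1/2}/5\rfloor,\qquad w=5J_0r_0 .
\]
Then $R\le w\le\ell/4$ and $2r_0<\ell\le n$. By \eqref{e:pliss} and the choice of $\delta$,
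\begin{equation}\label{e:plateau}
a(r_0)\le(1+\eps)\alpha .
\end{equation}
A \emph{half-side} is one of the eight images of $[\ell,\ell+R]\times[0,\ell+R]$ under the symmetries of the square.

\begin{lemma}[Steering]\label{lem:steer}
Let $B$ be a rectangle and $B',D\subset V$. Suppose that for each $y\in B^{+w}\setminus B$ we have $Q_{\ell+R}(y)\subset D$, and $\bar y+F\subset B'$ for some half-side $F$. Then $B\leads B'$ in $D$ with error $\beta_*$.
\end{lemma}

\begin{proof}
Start the process from $\{o\}$, and let $\tau$ be the first time at which it has a site with $|x|\ge r_0$. Until then it stays in $Q_{2r_0}$. For $S\subset Q_{2r_0}$, let $p(S)$ be the probability that the process started from $S$ visits $\{|x|\ge\ell\}$. By the Markov property and \eqref{e:plateau},
\[
\E\big[1-p(\xi_\tau);\ \tau<\infty\big]=a(r_0)-a(\ell)\le\eps\alpha .
\]
Since $\P(\tau<\infty)\ge\alpha$, it follows that
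\begin{equation}\label{e:goodset}
\P\big(\tau<\infty,\ p(\xi_\tau)\ge1-2\eps\big)\ge\alpha/2 .
\end{equation}

If $p(S)\ge1-2\eps$, then $\xi^{S,Q_{\ell+R}}$ misses all eight half-sides with probability at most $2\eps$. By the Harris--FKG inequality, some half-side $F$, depending on $S$, then satisfies
\[
h_{Q_{\ell+R}}(S;F)\ge g:=1-(2\eps)^{1/8}.
\]
The law of $\xi_\tau$ is invariant under the symmetries of the square, and these act transitively on the half-sides. So \eqref{e:goodset} implies that, for \emph{every} half-side $F$,
\begin{equation}\label{e:everyF}
\P\big(\tau<\infty,\ h_{Q_{\ell+R}}(\xi_\tau;F)\ge g\big)\ge\alpha/16 .
\end{equation}

Now let $\G'=\{S:h_D(S;B')\ge g\}$. Translating \eqref{e:everyF} to $y$, with the half-side supplied by the hypothesis, we obtain
\[
h_{Q_{2r_0}(y)}(\{y\};\G')\ge\alpha/16\qquad\text{for all }y\in B^{+w}\setminus B .
\]
By Proposition \ref{prop:hit} and Lemma \ref{lem:attempts}, $B\leads\G'$ in $D$ with error $(1-K^{-1/4})^{J_0}\le\exp(-K^{1/4}/6)$. Lemma \ref{lem:restart} completes the proof.
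\end{proof}

For an integer $v\ge R$, let $\TT(v,\beta)$ be the statement that, for all $z\in\Z^2$ and all unit vectors $e\in\Z^2$,
\[
Q_{4v}(z)\leads Q_{4v}(z+ve)\quad\text{in }Q_{10v}(z)\text{ with error }\beta .
\]

\begin{lemma}[Moving a square]\label{lem:move}
The statement $\TT(u,L_0^{-4})$ holds.
\end{lemma}

\begin{proof}
Take $z+ue$ as the origin of the plane, and write $I(s)=[-s,s]$. Then $Q_{4u}(z)$ is contained in the first of the rectangles
\[
A_1=I(\tfrac52\ell)^2,\qquad A_2=I(\tfrac32\ell+w)\times I(\tfrac52\ell+w),\qquad A_3=I(\tfrac32\ell+2w)^2,
\]
and the last of them is contained in $Q_{4u}(z+ue)$.

For $y\in A_1^{+w}$, choose the half-side that moves the first coordinate in the direction of zero by an amount in $[\ell,\ell+R]$, and the second in the direction of zero by an amount in $[0,\ell+R]$. Either direction may be used for a coordinate that vanishes. Since $R\le w$, this half-side $F$ satisfies $\bar y+F\subset A_2$. Exchanging the roles of the coordinates takes each $y\in A_2^{+w}$ into $A_3$.

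In both steps $Q_{\ell+R}(y)\subset Q_{5\ell}(z)=Q_{10u}(z)$. Two applications of Lemma \ref{lem:steer} give the claim, by \eqref{e:epsK}.
\end{proof}

\subsection{Renormalization}
We first record a union bound. Assume $\TT(v,\beta)$. Let $Z$ be a finite subset of $v\Z^2$ that is connected under steps of length $v$, and let $D$ contain $Q_{10v}(z)$ for all $z\in Z$. If a process visits some but not all of the squares $Q_{4v}(z)$, $z\in Z$, then it visits one of two adjacent squares and misses the other. Hence, for $U\supset D$ and $S$ disjoint from $D$,
\begin{equation}\label{e:chain}
\P\big(\xi^{S,U}\text{ visits some but not all of the }Q_{4v}(z),\ z\in Z\ \big|\ \F(D^c)\big)\le4\beta\,\#Z .
\end{equation}

\begin{lemma}[Improving the error]\label{lem:improve}
If $L\ge L_0$ is an integer, then $\TT(v,L^{-4})$ implies $\TT(Lv,2^{-\lfloor L/30\rfloor})$.
\end{lemma}

\begin{proof}
By translation we may take $z=0$. Let $J=\lfloor L/30\rfloor$, and define
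\[
B_j=Q_{4Lv+30v(J-j)},\qquad B_j'=B_j^{+15v}=:Q_{\rho_j}.
\]
For $1\le j\le J$, consider the ring $Z_j=\{z\in v\Z^2:\|z\|_\infty=\rho_j\}$. It is connected and has at most $40L$ points, and $Q_{10v}(z)\subset B_{j-1}\setminus B_j$ for every $z\in Z_j$.

A process that arrives at $B_j'$ from outside visits $Q_{4v}(z)$ for some $z\in Z_j$, since $R\le v$. Moreover $\rho_j+4v\le5Lv$, so the square $Q_{4v}(\rho_je)$ is contained in $Q_{4Lv}(Lve)$. By \eqref{e:chain},
\[
B_j'\leads Q_{4Lv}(Lve)\quad\text{in }B_{j-1}\setminus B_j\text{ with error }160L^{-3}\le\tfrac12 .
\]
The claim follows from Lemma \ref{lem:repeat}, as $B_J=Q_{4Lv}$ and $B_0\subset Q_{10Lv}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:space}]
Put $u_0=u$ and $\beta_0=L_0^{-4}$, and define
\[
L_{i+1}=L_i^2,\qquad u_{i+1}=L_iu_i,\qquad\beta_{i+1}=2^{-\lfloor L_i/30\rfloor}.
\]
Then $u_i=uL_i/L_0$, and $\beta_i\le L_i^{-4}$ by \eqref{e:L0}. Lemmas \ref{lem:move} and \ref{lem:improve} show that $\TT(u_i,\beta_i)$ holds for every $i$.

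Let $E_i$ be the event that the process started from $\{o\}$ visits $\{|x|\ge20u_i\}$. Apply \eqref{e:chain} with $D=V\setminus Q_{9u}$ and
\[
Z=\{z\in u_i\Z^2:20u_i\le\|z\|_\infty\le40u_{i+1}\}.
\]
On $E_i$, one of the corresponding squares is visited. Off $E_{i+1}$, the square centred at $(40u_{i+1},0)$ is not. Since $\#Z\le(81L_i)^2$,
\begin{equation}\label{e:escape}
\P\big(E_i\setminus E_{i+1}\ \big|\ \text{noise in }Q_{9u}\big)\le3\cdot10^4\,L_i^2\beta_i .
\end{equation}
The right-hand sides sum to at most $1/4$, because $L_0\ge1000$.

The event that the process visits $\{|x|\ge8u\}$ is determined by the noise in $Q_{9u}$, and it contains every $E_i$. Therefore
\[
a(20u)-a(\infty)\le\tfrac14a(8u).
\]
Since $r_0\le8u$ and $20u\le n$, we conclude from \eqref{e:plateau} that $a(\infty)\ge\alpha-(1+\eps)\alpha/4>0$.

For \eqref{e:tail}, let $r\ge20u_1$ and choose $i\ge1$ with $20u_i\le r<20u_{i+1}$. Then $L_i\ge c(r/u)^{1/2}$. Summing \eqref{e:escape} over the indices from $i$ onwards gives
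\[
a(r)-a(\infty)\le C\exp(-cL_i^{1/2})\le C\exp\big(-c'(r/u)^{1/4}\big).
\]
As $u\le n_0$, this is \eqref{e:tail}. For $r<20u_1\le L_0n_0$, the bound holds after increasing $C$.
\end{proof}

\section{Long survival forces large displacement: proof of Proposition \ref{prop:time}}\label{sec:time}

Start the process from $\{o\}$. Let $X_s=\max\{\bar x_1:x\in\xi_s\}$, with $X_s=-\infty$ after the extinction time $\zeta$. Define
\begin{equation}
\Sigma(t)=\int_0^t\theta(s)\dd s=\E[\zeta\wedge t],\qquad q(t,r)=\frac1{\Sigma(t)}\int_0^t\P(X_s\ge r)\dd s .
\end{equation}
Thus $q(t,r)$ is the proportion of the expected lifetime, up to time $t$, during which the process extends at least $r$ to the right. By reflection symmetry,
\begin{equation}\label{e:half}
\P(X_s\ge0)\ge\theta(s)/2 .
\end{equation}
We show that $r$ can be doubled without decreasing $q$, at the price of a bounded factor in time.

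\subsection{A renewal sequence of subprocesses}
Fix an integer $t\ge1$ and a level $\rho\in\Z$. Let $\sigma_1$ be the first time $s\ge t$ with $X_s\ge\rho$. At time $\sigma_1$, restart the process from a single site of $\xi_{\sigma_1}$ whose first planar coordinate is maximal, chosen by a fixed rule. We call the restarted process the first \emph{child}. Let $\zeta_1$ be its lifetime, and put $\tau_1=\zeta_1\wedge t$.

Inductively, launch child $i+1$ in the same way at the first time $\sigma_{i+1}\ge\sigma_i+\tau_i$ at which $X\ge\rho$. If $\sigma_i=\infty$, let child $i$ be an independent auxiliary copy of the process. Write $X^{(i)}_s$ for the rightmost position of child $i$ at age $s$, relative to its starting site.

By the strong Markov property, the trajectories $(X^{(i)}_s)_{0\le s\le\tau_i}$ are independent copies of $(X_s)_{0\le s\le\zeta\wedge t}$, and they are independent of $\xi_t$. By monotonicity, when $\sigma_i<\infty$,
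\begin{equation}\label{e:child}
X_{\sigma_i+s}\ge\rho+X^{(i)}_s\qquad\text{for all }s\ge0 .
\end{equation}
Let $N(v,\rho)$ be the Lebesgue measure of $\{s\in[t,v]:X_s\ge\rho\}$. Every time in $[t,\sigma_i)$ at which $X\ge\rho$ lies in one of the intervals $[\sigma_j,\sigma_j+\tau_j)$ with $j<i$. Hence
\begin{equation}\label{e:cover}
\sigma_i>v\quad\Longrightarrow\quad N(v,\rho)\le\tau_1+\dots+\tau_{i-1}.
\end{equation}

\begin{lemma}[Adding displacements]\label{lem:add}
Suppose that $q(t,r)\ge q$, where $q\in(0,1]$. Then for all $\rho$, all $v\ge t$ and all $M>0$,
\[
\P\big(N(v,\rho)\ge M,\ N(v+t,\rho+r)<qM/8\big)\le\theta(t)\,\frac{18t}{qM}.
\]
\end{lemma}

\begin{proof}
The event implies $\xi_t\ne\varnothing$, so we may assume that $M\ge18t$. Let $\nu=\lfloor M/(2\Sigma(t))\rfloor$. Since $\Sigma(t)\le t$, we have $\nu\ge M/(4\Sigma(t))$. Define
\[
Y_i=\int_0^{\tau_i}\mathbf 1\{X^{(i)}_s\ge r\}\dd s .
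\]
Both $\tau_i$ and $Y_i$ lie in $[0,t]$, so their variances are at most $t$ times their means. Also $\nu\,\E\tau_1\le M/2$ and $\nu\,\E Y_1\ge qM/4$. By Chebyshev's inequality,
\[
\P\Big(\sum_{i\le\nu}\tau_i\ge M\Big)\le\frac{2t}M,\qquad\P\Big(\sum_{i\le\nu}Y_i<\frac{qM}8\Big)\le\frac{16t}{qM}.
\]
These two events are independent of $\xi_t$.

Suppose that neither occurs and that $N(v,\rho)\ge M$. Then $\sigma_\nu\le v$ by \eqref{e:cover}. The intervals $[\sigma_i,\sigma_i+\tau_i)$ are disjoint, so \eqref{e:child} gives $N(v+t,\rho+r)\ge\sum_{i\le\nu}Y_i\ge qM/8$.
\end{proof}

\subsection{Doubling the displacement}
Applying Lemma \ref{lem:add} twice doubles the displacement, but squares the proportion $q$. We recover the loss by waiting for a long-lived child.

\begin{lemma}[Doubling]\label{lem:double}
Let $0<q\le2^{-12}$, and let $k=k(q)$ be the power of two in $[2^{14}q^{-3},2^{15}q^{-3})$. Suppose that the integer $t$ satisfies
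\begin{equation}\label{e:goodtime}
\Sigma(t)\le2t\,\theta(t),\qquad\theta(kt)\ge k^{-1/12}\theta(t).
\end{equation}
If $q(t,r)\ge q$, then $q(s,2r)\ge2q$ for all $s\ge4kt$.
\end{lemma}

\begin{proof}
Suppose that the process survives until time $kt$. Then either it meets $\{\bar x_1\ge0\}$ during at least half of $[t,kt]$, or it meets $\{\bar x_1\le0\}$ during at least half of $[t,kt]$. By symmetry,
\[
\P\big(N(kt,0)\ge kt/4\big)\ge\theta(kt)/2 .
\]
Put $v=(k+2)t$ and $M=q^2kt/256$. Two applications of Lemma \ref{lem:add} give
\begin{equation}\label{e:twice}
\P\big(N(v,2r)\ge M\big)\ge\frac{\theta(kt)}2-\theta(t)\Big(\frac{72}{qk}+\frac{576}{q^2k}\Big).
\end{equation}

Now consider the children launched at level $\rho=2r$. Let $I$ be the first index with $\zeta_I>t$. It is geometric with parameter $\theta(t)$, so Wald's identity gives
\[
\E[\tau_1+\dots+\tau_I]=\Sigma(t)/\theta(t)\le2t .
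\]
By \eqref{e:cover}, Markov's inequality and independence from $\xi_t$,
\[
\P\big(N(v,2r)\ge M,\ \sigma_I>v\big)\le\theta(t)\,\frac{2t}M=\theta(t)\,\frac{512}{q^2k}.
\]
Our choice of $k$ ensures that $1160/(q^2k)\le k^{-1/12}/4$. With \eqref{e:goodtime} and \eqref{e:twice}, this yields
\begin{equation}\label{e:launch}
\P(\sigma_I\le v)\ge\tfrac14k^{-1/12}\theta(t).
\end{equation}

The event $\{\sigma_i\le v,\ I\ge i\}$ is determined at time $\sigma_i$, and the entire future of child $i$ is independent of it. Summing over $i$, we see that conditionally on $\sigma_I\le v$, child $I$ has the law of the process conditioned on $\zeta>t$.

Let $s\ge4kt$, so that $v\le s/2$. Using \eqref{e:child}, and then \eqref{e:half} and \eqref{e:launch},
\[
\Sigma(s)\,q(s,2r)\ge\frac{\P(\sigma_I\le v)}{\theta(t)}\int_t^{s/2}\P(X_{s'}\ge0)\dd s'\ge\tfrac18k^{-1/12}\big(\Sigma(s/2)-\Sigma(t)\big).
\]
By \eqref{e:goodtime} we have $\Sigma(s/2)\ge kt\,\theta(kt)\ge2\Sigma(t)$. Also $\Sigma(s)\le2\Sigma(s/2)$, since $\theta$ is non-increasing. Thus $\Sigma(s/2)-\Sigma(t)\ge\Sigma(s)/4$, and
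\[
q(s,2r)\ge k^{-1/12}/32\ge2^{-7}q^{1/4}\ge2q .\qedhere
\]
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{prop:time}]
We first obtain a displacement of one. By Assumptions \ref{ass:B} and \ref{ass:C}, there is a time $t_0$ with $p_0:=\P(X_{t_0}\ge1)>0$. Restarting at time $t_0$ and using \eqref{e:half} gives $\P(X_{t_0+s}\ge1)\ge p_0\theta(s)/2$. Hence
\begin{equation}\label{e:start}
q(s,1)\ge q_0:=\min\{p_0/4,\,2^{-12}\}\qquad\text{for all }s\ge2t_0 .
\end{equation}

Next we find many times that satisfy \eqref{e:goodtime}. For $0\le i\le m$ put $y_i=-\log_2\theta(2^i)$. This sequence is non-decreasing, and it lies in $[0,m/100]$. Call $i$ \emph{good} if
\[
|y_j-y_i|\le|j-i|/12\qquad\text{for all }0\le j\le m .
\]
Consider the indices for which this fails with some $j<i$. Take the largest such $i$ and a corresponding $j$, remove the interval $(j,i]$, and repeat among the indices at most $j$. The removed intervals are disjoint, and each has length less than $12(y_i-y_j)$. So there are at most $0.12m$ such indices. The same bound holds for failures with $j>i$. For large $m$, at least $m/4$ of the indices in $[m/4,3m/4]$ are therefore good.

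Let $i$ be one of them, and put $t=2^i$. Then $\theta(s)\le(2t/s)^{1/12}\theta(t)$ for $1\le s\le t$, and $t\theta(t)\ge2^{0.24m}$. Integrating gives $\Sigma(t)\le1+\frac65t\theta(t)\le2t\theta(t)$. The second condition in \eqref{e:goodtime} holds for every power of two $k\le2^{m/4}$. For large $m$, this includes $k(q)$ for all $q\ge q_0$.

Starting from \eqref{e:start}, apply Lemma \ref{lem:double} repeatedly, each time at the first of these good times at which the conclusion of the previous step is available. Each step doubles $r$ and replaces $q$ by $\min\{2q,2^{-12}\}$. After a number of steps that does not depend on $m$, using up a number of good indices that does not depend on $m$, we reach $q=2^{-12}$. From then on $4k(q)=2^{52}$, so each step uses up at most $52$ good indices.

For large $m$ we can thus perform $\lfloor m/250\rfloor$ steps. With $r=2^{\lfloor m/250\rfloor}$ we obtain $q(T,r)\ge2^{-12}$, and consequently
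\[
a(r)\ge\frac1T\int_0^T\P(X_s\ge r)\dd s\ge2^{-12}\,\frac{\Sigma(T)}T\ge2^{-12}\,\theta(T).\qedhere
\]
\end{proof}

\section{Finite boxes and the near-critical regime: proofs of the corollaries}\label{sec:cor}

In this section we use the usual construction of oriented percolation and the contact process by open paths. In this construction, the process started from a set is the union of the processes started from its elements.

\begin{proof}[Proof of Corollary \ref{cor:box}]
The process in $\Lambda_L$ is non-empty at time $t$ with probability at most $(2L+1)^d\theta(t)$. By Theorem \ref{thm:crit}, this is at most $1/2$ at some integer time $t_L\le CL^{d/\kappa}$. By the Markov property and monotonicity, the probability at time $t$ is at most $2^{-\lfloor t/t_L\rfloor}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:near}]
(i) Couple the processes at $\lambda_c$ and $\lambda$ by adding bonds or infection arrows. They agree up to time $t$ unless an additional bond or arrow leaves a site occupied by the critical process. Both models spread at most linearly, so $\E_{\lambda_c}\#\xi_s\le C(1+s)^d$. Hence, for $t\ge1$,
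\[
\theta_\lambda(\infty)\le\theta_\lambda(t)\le Ct^{-\kappa}+C\eps t^{d+1}.
\]
Now take $t=\eps^{-1/(d+2)}$.

(ii) We use the mean-field lower bound $\theta_\lambda(\infty)\ge c\eps$, valid for small $\eps=\lambda-\lambda_c>0$. It is proved in \cite{AB} for oriented percolation and in \cite{AJ} for the contact process. By \eqref{e:ainf}, the hypothesis of Proposition \ref{prop:space} then holds for some $n_0\le C\eps^{-1/\delta_0}$. By symmetry, the probability to be bounded is at most $d\,(a(r)-a(\infty))$. The claim now follows from \eqref{e:tail}.

(iii) We follow the decision-tree argument of \cite{DRT}. The inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS} implies the following. If an event $A$ depending on finitely many bonds is determined by a randomized algorithm that reveals each bond with probability at most $\pi$, then
\[
\P(A)\big(1-\P(A)\big)\le\frac\pi2\sum_e\P(e\text{ is pivotal for }A).
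\]

Take $A=\{\xi_t\ne\varnothing\}$, with $t$ an integer. Choose a level $s\in\{1,\dots,t\}$ uniformly. Among the finitely many bonds on which $A$ depends, explore the open paths forwards and backwards from level $s$. This determines $A$. By invariance under time reversal, a bond between levels $j$ and $j+1$ is revealed with probability at most $\theta(j-s)$ if $j\ge s$, and at most $\theta(s-j-1)$ otherwise. For $\lambda\le\lambda_c$, Theorem \ref{thm:crit} therefore allows $\pi\le2\Sigma(t)/t\le Ct^{-\kappa}$.

Since $1-\theta_\lambda(t)\ge(1-\lambda_c)^{\#\Ncal}>0$, Russo's formula gives
\[
\frac{\partial}{\partial\lambda}\log\theta_\lambda(t)\ge ct^\kappa\qquad(0<\lambda\le\lambda_c).
\]
Integrating, we find $\theta_{\lambda_c-\eps}(t)\le\exp(-c\eps t^\kappa)$. At time $t_\eps=\lceil\eps^{-2/\kappa}\rceil$, and for small $\eps$, it follows that
\[
\E\#\xi_{t_\eps}\le(2Rt_\eps+1)^d\exp(-c/\eps)\le e^{-1}.
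\]
The expected size is submultiplicative in time, so $\theta_\lambda(t)\le\exp(-\lfloor t/t_\eps\rfloor)$.
\end{proof}

\end{document}
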